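\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newcommand{\IH}{\mathbb H}\newcommand{\IP}{\mathbb P}
\newcommand{\IC}{\mathbb C}\newcommand{\IZ}{\mathbb Z}
\newcommand{\IQ}{\mathbb Q}\newcommand{\IR}{\mathbb R}
\newcommand{\IQbar}{\overline{\mathbb Q}}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}\newcommand{\cM}{\mathcal M}
\newcommand{\fA}{\mathfrak A}\newcommand{\fB}{\mathfrak B}
\newcommand{\fL}{\mathfrak L}\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}\newcommand{\fc}{\mathfrak c}
\newcommand{\lD}{\mathsf L}\newcommand{\N}{\mathrm N}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\GL}{\mathrm{GL}}
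\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Imm}{Im}\DeclareMathOperator{\Ree}{Re}

\begin{document}
\title{Integral CM points on Hilbert modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that only finitely many generic CM points on a Hilbert modular variety are integral with respect to the divisor of a modular form, unless this divisor has a non-special component of real type. Divisors of real type are covered as soon as they have enough independent components. The main step is an improvement of Liouville's inequality for the distance from a CM point to a hypersurface. To obtain it we pair the point with its complex conjugate and construct an auxiliary form on a Hecke cover whose level is a product of many small split primes. These primes come from the recent zero-free half-plane for Dirichlet $L$-functions. A polylogarithmic counting result and the averaged Colmez formula complete the proof.
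\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a totally real number field of degree $g\ge2$. By $X$ we mean the coarse moduli space over $\IQ$ of principally polarised abelian varieties of dimension $g$ with real multiplication by $\cO_F$. We embed its Baily--Borel compactification $X^*$ in a projective space $\IP^M$ by modular forms of even parallel weight with rational Fourier coefficients, and write $h$ for the resulting Weil height.

A point $x\in X(\IQbar)$ is called a \emph{generic CM point} if the endomorphism ring of its abelian variety is the maximal order of a CM-field $K$ with $[K:F]=2$, and if either the normal closure of $K$ has degree $2^g$ over that of $F$, or $K$ is cyclic quartic. For $g=2$ these are all simple abelian surfaces on $X$ with CM by a maximal order.

Let $k$ be a number field. By a \emph{form} over $k$ we mean a non-constant homogeneous polynomial $f$ on $\IP^M$ with coefficients in $\cO_k$ that does not vanish identically on $X$. If $x=[x_0:\dots:x_M]$ has coordinates in a number field $k'\supseteq k$ and $f(x)\ne0$, put
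\[
n_f(x)=\frac1{[k':\IQ]}\log\N\bigl(f(x_0,\dots,x_M)\,(x_0\cO_{k'}+\dots+x_M\cO_{k'})^{-\deg f}\bigr)\ge0 .
\]
We say that $x$ is \emph{integral} with respect to $f$ if $n_f(x)=0$, that is, if $x$ does not meet the divisor of $f$ modulo any prime.

Habegger and Pazuki \cite{HP} proved the finiteness of the set of genus $2$ curves with potentially good reduction everywhere and CM by the maximal order of a cyclic quartic field containing a given real quadratic field. Such curves define CM points that are integral with respect to the divisor of products of elliptic curves. This led them to ask whether Vojta's theorem on integral points \cite{Vojta} has a counterpart on Shimura varieties. Their divisor is special, so it is given by algebraic equations in the uniformising coordinates, and their proof depends on this. Most divisors are not special, and for $g\ge3$ none is.

A \emph{Hecke correspondence} is the image in $X\times X$ of the graph of an element of $\GL_2^+(F)$ acting on $\IH^g$. An irreducible hypersurface $D\subset X_\IC$ is \emph{of real type} if there is a Hecke correspondence $T$ such that
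\[
\{x\in D(\IC);\ (x,\overline x)\in T\}
\]
is Zariski dense in $D$. Our main result answers their question for generic CM points and divisors that are not of real type.

\begin{thm}\label{thm:finite}
Let $f$ be a form over $k$. Suppose that, for every embedding $k\to\IC$, each irreducible component of the zero set of $f$ in $X$ is special or is not of real type. Then only finitely many generic CM points are integral with respect to $f$.
\end{thm}

The corresponding problem for torsion points is Ih's Conjecture, proved in dimension one by Baker, Ih, and Rumely \cite{BIR}. For singular moduli there are the results of Habegger \cite{Hab15}, Bilu--Habegger--K\"uhne \cite{BHK}, Li \cite{Li}, and Herrero--Menares--Rivera-Letelier \cite{HMR}. In all of them the divisor is special, or it is a point on a curve and linear forms in logarithms are available. Dimitrov and Habegger \cite{DH} treated essentially atoral divisors in $\mathbb G_m^n$, and our hypothesis is modelled on theirs. They reduce to one variable using algebraic subgroups. A generic CM point lies on no proper special subvariety of positive dimension, so no such reduction is possible here. We know of no earlier finiteness result for a non-special divisor on $X$.

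\begin{ex}\label{ex}
The hypothesis holds for almost all forms over $\IQ(i)$. By the theorems of Bertini and Lefschetz, the forms of given degree in a dense Zariski open set cut out a smooth hypersurface $D$ whose preimage $\widetilde D\subset\IH^g$ is connected. Let $D,D'$ be two such hypersurfaces with $\gamma\widetilde D=\widetilde D'$ for some $\gamma\in\GL_2^+(F)$. The Hilbert modular group $\Gamma$ and its conjugate $\gamma\Gamma\gamma^{-1}$ both stabilise $\widetilde D'$, so they generate a discrete group by Lemma \ref{lem:geom}(ii). But $\Gamma$ is a maximal discrete subgroup of $\SL_2(F)$, as its closure at each prime is maximal compact. So $\gamma$ normalises $\Gamma$ and induces one of finitely many automorphisms $\alpha$ of $X$.

In particular, $D$ can be of real type only if $\overline D=\alpha D$ for such an $\alpha$. Hence Theorem \ref{thm:finite} applies to all forms of given degree over $\IQ(i)$ outside a proper real algebraic subset of the space of forms.
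\end{ex}

Let us describe the proof. By the product formula, $(\deg f)h(x)$ is the sum of $n_f(x)$ and the mean of $-\log\|f\|$ over the conjugates of $x$. The averaged Colmez formula shows $h(x)\gg\log|\Delta_K|$, so it suffices to prove that this mean is $o(h(x))$. Equidistribution alone cannot do this. If $x$ has degree $d$, then Liouville's inequality allows one conjugate to lie within $e^{-cdh(x)}$ of the divisor $D$, and this conjugate would account for the whole height.

We therefore have to improve on Liouville's inequality. If $x$ is close to $D$, then $(x,\overline x)$ is close to $Y=D\times\overline D$. This set has codimension two, whereas the degree of $(x,\overline x)$ is still $O(d)$. Now take $r$ small primes that split in $K$. They give a cover of $X\times X$ with $2^r$ maps to $X\times X$, and these maps send a lift of $(x,\overline x)$ to $2^r$ of its Galois conjugates. Since the codimension is two, a modular form of weight about $2^{r/2}$ can vanish on all $2^r$ preimages of $Y$. Its value at the lift is very small at $2^r$ places, and the product formula gains a factor $2^{r/2}$. The argument fails only if $(x,\overline x)$ lies on a Hecke correspondence that carries $D$ to $\overline D$.

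The gain exceeds every power of $\log d$, but it is less than any power of $d$. So we must also show that only $(\log d)^{O(1)}$ conjugates come very close to $D$. Together, these estimates give an asymptotic formula. They also give a defect relation that needs no hypothesis on real points. Call two irreducible hypersurfaces \emph{Hecke equivalent} if one is a component of the image of the other under a Hecke correspondence.

\begin{thm}\label{thm:quant}
Let $\epsilon>0$. Each of the following inequalities holds for all but finitely many generic CM points $x$.
\begin{enumerate}
\item[(i)] If $f$ is as in Theorem \ref{thm:finite}, then
\[
|n_f(x)-(\deg f)\,h(x)|\le\epsilon h(x).
\]
\item[(ii)] Let $k$ have $s$ archimedean places and let $f_1,\dots,f_q$ be forms over $k$. Suppose that, for every embedding $k\to\IC$ and all $i\ne j$, no component of the zero set of $f_i$ in $X$ is Hecke equivalent to a component of that of $f_j$. Then
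\[
\sum_{i=1}^q\frac{n_{f_i}(x)}{\deg f_i}\ge\bigl(q-2^{g-1}s-\epsilon\bigr)h(x).
\]
\end{enumerate}
\end{thm}

By Example \ref{ex}, the hypothesis in (ii) holds on a dense Zariski open set of tuples of forms. For instance, a Hilbert modular surface has only finitely many generic CM points that are integral with respect to three general hyperplane sections defined over $\IQ$.

We rely on one unrefereed result, the theorem of OpenAI \cite{OpenAI} that no Dirichlet $L$-function vanishes in $\Ree s>7/8$. It enters only in Lemma \ref{lem:primes}. Any fixed zero-free half-plane, and in particular the Generalised Riemann Hypothesis, would serve as well.

Several of our steps adapt known ideas. Garcia-Fritz and Pasten \cite{GP} bound greatest common divisors using sections that vanish in codimension two. Intersecting a subvariety with a Hecke translate at a small split prime is Edixhoven's method \cite{Edixhoven}, and the use of the stabiliser of a point to linearise a germ is familiar from Chai's work \cite{Chai}. Our counting argument follows Habegger's approximate version \cite{Hab18} of the Pila--Wilkie Theorem. It uses the parametrisation of Binyamini, Novikov, and Zak \cite{BNZ}, and Binyamini's combination \cite{Binyamini} of multiplicity estimates with Brownawell's inequality.

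We do not settle the question of Habegger and Pazuki in full. A single non-special hypersurface of real type remains out of reach, as does the toral case in \cite{DH}. We do not treat non-maximal orders or $S$-integral points. The latter would require $p$-adic versions of Section \ref{sec:arch}.

Section \ref{sec:not} fixes notation and recalls two Diophantine tools. Section \ref{sec:hmv} collects facts on $X$ and its CM points. We improve Liouville's inequality in Section \ref{sec:approx}, count conjugates near a divisor in Section \ref{sec:arch}, and prove the theorems in Section \ref{sec:proofs}.

\section{Notation}\label{sec:not}

We take $\IQbar\subset\IC$. We write $\dist$ for the chordal distance on projective space, and put $\|f(x)\|=|f(x)|/\max_i|x_i|^{\deg f}$. The same notation is used for multihomogeneous polynomials. The degree of a closed set is the sum of the degrees of its components. The \emph{size} of a polynomial is the maximum of its degree and the affine logarithmic height of its coefficient vector.

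From now on $x$ runs through an infinite sequence of distinct generic CM points. We suppress the index, and assertions are meant for all but finitely many terms. We abbreviate
\[
\Delta=|\Delta_K|,\qquad \lD=\log\Delta,\qquad d=[\IQ(x):\IQ],\qquad h=h(x).
\]
Each $K$ gives finitely many points, so $\Delta\to\infty$. The letter $C$ denotes large constants that do not depend on the term of the sequence. A quantity is called \emph{small} if it is at most $\exp((\log\lD)^C)$ for some $C$. Powers of $\lD$ are small, and small quantities are $\Delta^{o(1)}$.

\begin{thm}[Brownawell \cite{Brownawell}]\label{thm:brown}
Let $k\subset\IC$ be a number field and let $P_i\in k[a_1,\dots,a_n]$ be polynomials of size at most $S\ge2$. If they have no common zero within distance $\delta\le1$ of $\omega\in\IC^n$, then
\[
\log\max_i|P_i(\omega)|\ge-S^{C(n,k)}\log\bigl((2+|\omega|)/\delta\bigr).
\]
\end{thm}

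Brownawell works over $\IZ$. The general case follows on adding a variable for a primitive element of $k$.

We also need the Bombieri--Vaaler form of Siegel's Lemma \cite[\S2.9]{BG}. Suppose a subspace of $\IQbar^N$ is defined over $\IQ$, has codimension at most $N/2$, and is cut out by linear equations of height at most $S$. Then it contains a non-zero integer vector of height at most $S+\log N$.

A closed subset of a fixed projective space, defined over a fixed number field, is called \emph{small} if it is cut out by polynomials of small size. Equivalently, it has small degree and its points of height below a small bound are Zariski dense. One implication follows from the arithmetic B\'ezout Theorem \cite{BGS} and Zhang's inequality \cite[Theorem 5.2]{Zhang95}. The other follows from the Bombieri--Vaaler Theorem, applied to the polynomials of degree equal to that of the set which vanish at these points.

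\section{Hilbert modular varieties}\label{sec:hmv}

\subsection{Distances and hypersurfaces}

We refer to \cite{vdG} for background. Let $\fc$ be the inverse different of $F$. The uniformisation $\pi:\IH^g\to X(\IC)=\Gamma\backslash\IH^g$ sends $\tau$ to the abelian variety with lattice $\Lambda_\tau=\cO_F+\fc\tau$. We have $\overline{\pi(\tau)}=\pi(-\overline\tau)$. The map $\pi$ is a local isomorphism except above the finitely many elliptic points, which are special. A \emph{leaf} is a subset of $\IH^g$ obtained by fixing all coordinates but one. As $\Gamma$ is an irreducible lattice, each leaf has dense image in $X$.

Fix a Siegel set
\[
\cS=\{\tau;\ |\Ree\tau_i|\le C,\ \Imm\tau_i\ge1/C,\ \Imm\tau_i\le C\Imm\tau_j\text{ for all }i,j\}
\]
and finitely many $\gamma_\nu\in\SL_2(F)$ such that the images of $\cS$ under the maps $\pi_\nu=\pi\circ\gamma_\nu$ cover $X$. Let $\cS'$ be a slightly larger Siegel set. For each $u\in X(\IC)$ we choose a representative $\tau\in\cS$ and call $y(u)=1+\sum_i\Imm\tau_i$ the \emph{depth} of $u$. Let $\rho$ denote the hyperbolic distance on $X(\IC)$.

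\begin{lem}\label{lem:dist}
We have $\dist\le C\rho$ on $X(\IC)$. Conversely, let $u\in X(\IC)$, $u'\in X^*(\IC)$, and $\lambda\ge0$ satisfy $\dist(u,u')\le e^{-C(y(u)+\lambda)}$. Then $u'\in X(\IC)$ and $\rho(u,u')\le e^{-\lambda}$.
\end{lem}
\begin{proof}
On $\cS'$ the largest of the Fourier series defining the embedding is bounded away from $0$, and their derivatives decay exponentially with the depth. This gives the first claim.

For the second, fix a Riemannian metric on a smooth toroidal compactification of a neat cover of $X$. By {\L}ojasiewicz's inequality, lifts of $u$ and $u'$ lie within $C\dist(u,u')^{1/C}$ of two points with the same image in $X^*$. The toroidal coordinates are exponentials of linear forms in $\tau$. So a point of depth $y$ has distance at least $2e^{-Cy}$ from the boundary, and within distance $e^{-Cy}$ of it the hyperbolic metric is at most $e^{Cy}$ times the Riemannian one. Apply this first at the lift of $u$ and then at the second of the two points.
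\end{proof}

\begin{lem}\label{lem:geom}
\begin{enumerate}
\item[(i)] Let $D\subsetneq X$ be closed. There is a finite union $D^{\rm sp}$ of proper special subvarieties that contains the image of every germ of an algebraic curve in $\pi^{-1}(D)$.
\item[(ii)] Let $D,D'$ be irreducible hypersurfaces with $D$ not special. An irreducible component $\widetilde D$ of $\pi^{-1}(D)$ has discrete stabiliser in $\SL_2(\IR)^g$. The elements of $\GL_2^+(F)$ that map a component of $\pi^{-1}(D)$ onto one of $\pi^{-1}(D')$ define only finitely many Hecke correspondences.
\end{enumerate}
\end{lem}
\begin{proof}
By the Ax--Lindemann Theorem \cite{KUY}, the image of a germ as in (i) lies in a weakly special subvariety of $D$ of positive dimension. The adjoint group of $X$ is $\IQ$-simple. So by Ullmo's Th\'eor\`eme 1.3 \cite{Ullmo}, such subvarieties are not Zariski dense in any proper Hodge generic subvariety. Part (i) follows by Noetherian induction.

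In (ii), $D$ is Hodge generic. By Andr\'e's theorem \cite{Andre} and $\IQ$-simplicity, the stabiliser $\Gamma_D$ of $\widetilde D$ in $\Gamma$ is Zariski dense in $\SL_2(\IR)^g$. So the Lie algebra of the full stabiliser is an ideal. It vanishes, for otherwise $\widetilde D$ would contain a leaf. Thus the stabiliser is discrete. It contains $\Gamma_D$ with finite index because $\Gamma_D\backslash\widetilde D$ has finite volume. The last claim follows, since $\Gamma$ permutes the components of each preimage transitively.
\end{proof}

\subsection{The Galois orbit}

Let $\Phi$ be a CM-type of $K$. We write $\cP=\cP(K,\Phi)$ for the set of points $\pi(\Phi(\tau))$ with $\tau\in K$, $\Phi(\tau)\in\IH^g$, and $\Lambda_\tau$ a fractional ideal of $K$. Its points correspond to pairs $(\Lambda,\xi)$ consisting of a fractional ideal and an element $\xi\in K$ defining a principal polarisation, up to scaling. At most $C$ points share the ideal class $[\Lambda]$. The set $\cP$ is stable under complex conjugation and equals $\cP(K,\overline\Phi)$. So the conjugates of $x$ lie in $2^{g-1}$ such sets.

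Since $x$ is generic, the absolute Galois group permutes the $2^g$ CM-types transitively. It also acts irreducibly on the rational character space of the torus $K^1=\ker\N_{K/F}$, so this torus is $\IQ$-simple.

By Shimura's Theorem 18.6 \cite{Shimura}, the Artin symbol of an ideal $\mathfrak b$ of the reflex field $K^*$ sends $(\Lambda,\xi)$ to $(\N_{\Phi^*}(\mathfrak b)^{-1}\Lambda,\N(\mathfrak b)\xi)$. Hence all points of $\cP$ generate the same abelian extension $H/K^*$, and $[H:\IQ]\le2^gd$ if $\cP$ contains a conjugate of $x$. Put $b=2^{g-2}$ and take $\mathfrak b=\N_\Phi(\fA)$ for an ideal $\fA$ of $K$. Counting the CM-types that contain two given embeddings yields
\[
\N_{\Phi^*}(\mathfrak b)=(\N(\fA)\,\fA/\overline\fA)^b,\qquad\N(\mathfrak b)=\N(\fA)^{2b}.
\]
So there is $\sigma_\fA\in\mathrm{Gal}(H/K^*)$ that acts on $\cP$ by
\begin{equation}\label{eq:galois}
\sigma_\fA(\Lambda,\xi)=\bigl((\overline\fA/\fA)^b\Lambda,\xi\bigr).
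\end{equation}

\begin{lem}\label{lem:cm}
Let $x'$ run over the conjugates of $x$.
\begin{enumerate}
\item[(i)] We have $\#Cl_K[2]=\Delta^{o(1)}$, $d=\Delta^{1/2+o(1)}$, and $h\ge\lD/C$.
\item[(ii)] The representative $\tau\in\cS$ of $x'$ has coordinates of degree at most $2g$ and height at most $C\lD$. Moreover, $y(x')\le C\Delta^{1/4}$.
\item[(iii)] The mean of $y(x')$ is at most $C$. Uniformly in $R\ge1$, at most $d\Delta^{o(1)}R^{-g}$ conjugates satisfy $y(x')\ge R$.
\item[(iv)] If $V$ is a fixed proper special subvariety, then $\dist(x',V)\ge e^{-C(y(x')+\lD)}$.
\end{enumerate}
\end{lem}
\begin{proof}
The bound on the $2$-torsion is \cite[Proposition 6.3]{Zhang05}. Modulo classes from $F$ we have $[\overline\fA/\fA]=[\fA]^{-2}$. So \eqref{eq:galois} and the Brauer--Siegel Theorem give the estimate for $d$. All CM-types are conjugate, so the averaged Colmez formula \cite{AGHM,YZ} computes the Faltings height of $x$ as
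\[
\frac14\lD+\frac12\frac{L'}{L}(1,\chi_{K/F})+O(1).
\]
This is at least $\frac{\sqrt5}{20}\lD-C$ by the lower bound for Euler--Kronecker constants used in \cite[Proposition 4.3(iv)]{HP}. The Faltings height and the Weil height bound each other linearly \cite[\S3]{Faltings}, and (i) follows.

The lattice of $x'$ is homothetic to a fractional ideal $\Lambda$ that is commensurable with $\cO_F+\cO_F\tau$, with bounded indices. So for a fixed integer $n\ge1$ the ideals $\fB=n\Lambda^{-1}$ and $\tau\fB$ are integral. Comparing covolumes gives
\begin{equation}\label{eq:depth}
y(x')^g\,\N(\fB)\le C\Delta^{1/2}.
\end{equation}
This proves (ii). By the divisor bound, it also proves the second claim in (iii). The classes $[\Lambda]$ of the conjugates over $K^*$ run evenly through a coset in $Cl_K$ with $\Delta^{1/2+o(1)}$ elements. By \cite[Proposition 5.9(i)]{HP}, the mean of $(\Delta^{1/2}/\N(\fB))^{1/2}$ over such a coset is bounded, for any choice of integral $\fB\in[\Lambda]^{-1}$. As $g\ge2$, the first claim in (iii) follows from \eqref{eq:depth}.

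The Hodge group of $x'$ is the simple torus $K^1$. So the tangent space at $x'$ of a special subvariety is a sum of coordinate axes. If it is non-zero, then the subvariety contains the image of a leaf and equals $X$. Hence $x'\notin V$. Since $\pi_\nu|_{\cS'}$ is definable \cite{KUY}, only finitely many components of $\pi_\nu^{-1}(V)$ meet $\cS'$. They are cut out in $\IH^g$ by polynomials over $\IQbar$. Liouville's inequality and (ii) give $\rho(x',V)\ge\Delta^{-C}$, and (iv) follows from Lemma \ref{lem:dist}.
\end{proof}

\begin{lem}\label{lem:primes}
At least $\lD$ primes of $F$ of norm at most $\lD^C$ split in $K$.
\end{lem}
\begin{proof}
By \cite{OpenAI} and the explicit formula, a non-trivial Dirichlet character $\chi$ modulo $n$ satisfies
\[
\sum_{\ell\le R}\chi(\ell)\log\ell\ll R^{7/8}(\log nR)^2,
\]
where $\ell$ runs over primes. This settles the cyclic quartic case. In the other case, some automorphism transposes two embeddings of $K$ and fixes the rest, as well as the normal closure of $F$. So $\Delta_K\Delta_F$ is not a square. By Stickelberger's theorem, if $\ell$ is odd and $\bigl(\frac{\Delta_K\Delta_F}{\ell}\bigr)=(-1)^{g+1}$, then an odd number of the primes of $F$ above $\ell$ split in $K$. The character sum estimate provides enough such $\ell$.
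\end{proof}

\subsection{Hecke covers}

Let $\fl_1,\dots,\fl_r$ be distinct primes of $F$ and $\fn=(\fl_1\cdots\fl_r)^b$. Let $X(\fn)$ classify pairs of principally polarised $\cO_F$-lattices $\Lambda,\Lambda'$ in the same polarised space with $(\Lambda+\Lambda')/\Lambda\cong\cO_F/\fn$. This is the Hilbert modular variety of level $\Gamma_0(\fn^2)$. It is defined over $\IQ$ and geometrically irreducible.

For $I\subseteq\{1,\dots,r\}$ let $p_I:X(\fn)\to X$ select the lattice that agrees with $\Lambda'$ at the $\fl_i$ with $i\in I$, and with $\Lambda$ elsewhere. These maps are distinct, finite, defined over $\IQ$, and of the same degree. They extend to the Baily--Borel compactifications. Each is induced by an element of $\SL_2(F)$, so all $p_I^*\cO(1)$ are isomorphic to one ample sheaf $\cM$ of modular forms. Faltings's bound for the variation of the height under isogenies \cite{Faltings} gives
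\begin{equation}\label{eq:isog}
h(p_J(u))\le C\bigl(1+h(p_I(u))+\log\N(\fn)\bigr).
\end{equation}

\section{Diophantine approximation}\label{sec:approx}

In this section $n\in\{1,2\}$ and $Z=X^n$, with the Segre embedding. The maps $X(\fn)^n\to Z$ are again denoted by $p_I$. Let $z\in\cP^n$ be a point whose coordinates are conjugates of $x$. We call $z$ \emph{free} if no subsequence lies on hypersurfaces of $Z$ that are defined over $\IQ$ and have small degree.

We say that $z$ \emph{clings} to a closed set $Y\subset Z$ if $\rho(z,Y)\le e^{-dh/S}$ for some small $S$. By Lemmas \ref{lem:dist} and \ref{lem:cm} we may use $\dist$ instead of $\rho$ here, and then we may also add the boundary to $Y$.

\subsection{Subvarieties of small degree}

\begin{prop}\label{prop:free}
If $n=1$, then $z$ is free. If $n=2$ and $z$ is not free, then along a subsequence $z$ lies on a union of Hecke correspondences that is defined over $\IQ$ and has small degree.
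\end{prop}
\begin{proof}
Suppose $z$ is not free. Let $m<\dim Z$ be minimal such that, along some subsequence, $z$ lies on a $\IQ$-irreducible subvariety $W$ of dimension $m$ and small degree. Pass to this subsequence. We have $m\ge1$ since $d$ is not small. By minimality, no conjugate of $z$ lies on a closed set over $\IQ$ of dimension less than $m$ and small degree. In particular, $W$ is smooth at every conjugate of $z$.

By Lemma \ref{lem:primes} there is a prime $\fl=\fL\overline\fL$ of small norm. Put $\sigma=\sigma_\fL$ and $\mathfrak T=(\overline\fL/\fL)^b$. Let $p,p':X(\fl^b)^n\to Z$ be the two maps. Write $\Lambda$ for the tuple of lattices of $z$. By \eqref{eq:galois}, the pair $(\mathfrak T^j\Lambda,\mathfrak T^{j+1}\Lambda)$ defines a point $\hat z_j$ with $p(\hat z_j)=\sigma^jz$ and $p'(\hat z_j)=\sigma^{j+1}z$.

By B\'ezout's Theorem, $p^{-1}(W)\cap p'^{-1}(W)$ has small degree with respect to $\cM$. The union of its components of dimension less than $m$ is defined over $\IQ$, so it does not contain $\hat z_j$. Both $p^{-1}(W)$ and $p'^{-1}(W)$ are smooth of dimension $m$ at $\hat z_j$. Hence their germs at $\hat z_j$ coincide. This holds for every $j$.

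View $\IH^{gn}$ as the space of polarised $F$-linear complex structures on the $n$ copies of $K\otimes\IR$, with base point $\tau$ given by $\Phi$. Each tuple $\mathfrak T^j\Lambda$ defines a uniformisation $\IH^{gn}\to Z$ that sends $\tau$ to $\sigma^jz$. We have shown that the germ $\widetilde W$ at $\tau$ of the preimage of $W$ does not depend on $j$.

Choose $j\ge1$ with $\fL^j=\alpha\cO_K$. Then $\mathfrak T^j$ is generated by $\mu=(\overline\alpha/\alpha)^b\in K^1$, so multiplication by $\mu$ preserves $\widetilde W$. As $\mu$ has infinite order and $K^1$ is $\IQ$-simple, the powers of $\mu$ are dense in the compact torus $K^1(\IR)$. So this torus preserves $\widetilde W$.

Take polydisc coordinates centred at $\tau$. If $\Phi=(\varphi_1,\dots,\varphi_g)$, then $\mu$ multiplies the $i$-th coordinate of each of the $n$ factors by $\varphi_i(\mu)^2$. Thus the torus contains all scalar rotations. A smooth germ that is stable under them is linear. So $\widetilde W$ is the germ of $E_1\oplus\dots\oplus E_g$, where $E_i\subseteq\IC^n$ is a subspace of the $i$-th weight space.

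If $n=1$, then $\widetilde W$ contains the germ of a leaf and $W=X$, a contradiction. Let $n=2$. By the case just proved, $W$ dominates both factors, so each $E_i$ maps onto both coordinate lines. If some $E_i$ equals $\IC^2$, then the fibres of $W$ over an open subset of the first factor contain images of leaves, and $W=Z$. This is again a contradiction.

So $\widetilde W$ is the germ of the graph of some $\gamma\in\mathrm{PGL}_2(\IC)^g$. By the Ax--Lindemann Theorem, the component of $W$ through $z$ is weakly special. Therefore $\gamma$ preserves $\IH^g$ and commensurates $\Gamma$. So it comes from $\GL_2^+(F)$, and this component is a Hecke correspondence. The other components are its Galois conjugates.
\end{proof}

\subsection{The auxiliary form}

\begin{prop}\label{prop:codim2}
If $z$ is free, then no subsequence of $z$ clings to a small closed set $Y\subset Z$ of codimension at least two.
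\end{prop}
\begin{proof}
Suppose the contrary and pass to the subsequence. Adding its conjugates, we may assume that $Y$ is defined over $\IQ$. Choose a small $S\ge\lD$ that bounds $\deg Y$ and the heights of a Zariski dense subset of $Y$, and such that
\[
\rho(z,Y)\le e^{-\lambda},\qquad\lambda=dh/S.
\]
Let $r$ be minimal with $2^r\ge S^B$, where $B\ge6$ is a large constant. Then $r\le(\log\lD)^C$. Choose distinct split primes $\fl_i=\fL_i\overline{\fL_i}$ for $1\le i\le r$ as in Lemma \ref{lem:primes}, and put $\widehat Z=X(\fn)^n$. Write $p_0=p_\emptyset$ and $p_i=p_{\{i\}}$. The degree of $p_0$ is $v=v_1\cdots v_r$, where $v_i\le\lD^C$ is the contribution of $\fl_i$. So $v$ is small and $\log v\le S$. Put $m=\dim Z$ and
\[
t=\lceil C_0(2^rS)^{1/2}\rceil
\]
with a large constant $C_0$. If $B$ is large enough, then $v_1+\dots+v_r\le t$.

\emph{Construction.} We consider polynomials of multidegree $(t,v_1,\dots,v_r)$ in the coordinates of $(p_0,p_1,\dots,p_r)$. They are sections of $\cM^{t'}$ with $t'\le2t$. The map $(p_1,\dots,p_r)$ identifies a general fibre of $p_0$ with a product of sets of $v_1,\dots,v_r$ points. So there are $v$ monomials of multidegree $(v_1,\dots,v_r)$ that are linearly independent on this fibre. Multiply them by a monomial basis in degree $t$ of the coordinate ring of $Z$. We obtain $N\asymp vt^m$ monomials that are linearly independent on $\widehat Z$.

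We ask that a linear combination of them vanish on $p_I^{-1}(Y)$ for all $I$. An ample, globally generated line bundle of degree $\delta$ on an irreducible projective variety of dimension $m'$ has at most $\delta+m'$ independent sections. Each $p_I^{-1}(Y)$ has dimension at most $m-2$ and degree at most $vS$. So the number of independent conditions is at most
\[
C2^rvSt^{m-2}\le N/2.
\]
The solution space is defined over $\IQ$. It is cut out by evaluation at points $u\in p_I^{-1}(Y)$ with $h(p_I(u))\le S$. By \eqref{eq:isog} these equations have height at most $CtS$. Siegel's Lemma gives a solution $P$ with integer coefficients that is not identically zero on $\widehat Z$. The sum $|P|$ of the absolute values of its coefficients satisfies $\log|P|\le CtS$.

\emph{Non-vanishing.} Put $\sigma_i=\sigma_{\fL_i}$ and $\sigma_I=\prod_{i\in I}\sigma_i$. By \eqref{eq:galois}, each $z'\in\cP^n$ has a lift $\hat z'\in\widehat Z$ with $p_I(\hat z')=\sigma_Iz'$ for all $I$. The image under $p_0$ of the zero set of $P$ is a hypersurface over $\IQ$ of degree at most $Cvt$, which is small. Since $z$ is free, $P$ does not vanish at the $H$-rational point
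\[
\mathbf z=(z,\sigma_1z,\dots,\sigma_rz).
\]
If $I\ne J$, then the locus $p_I=p_J$ lies in the zero set of a $2\times2$ minor, which is a non-zero section of $\cM^2$. The same argument shows $\sigma_Iz\ne\sigma_Jz$. So the $2^r$ automorphisms $\sigma_I$ of $H$ are distinct.

\emph{The product formula.} Fix $I$ and let $z'=\sigma_I^{-1}z$. As $H/K^*$ is abelian, the image of $\hat z'$ under $(p_0,\dots,p_r)$ is $\sigma_I^{-1}\mathbf z$. Moreover $p_I(\hat z')=z$. All our maps are induced by isometries of $\IH^{gn}$. So there is $u\in p_I^{-1}(Y)$ with $\rho(p_i(\hat z'),p_i(u))\le e^{-\lambda}$ for $0\le i\le r$. Since $P$ vanishes at $u$, Lemma \ref{lem:dist} gives
\[
\|P(\sigma_I^{-1}\mathbf z)\|\le Ct|P|e^{-\lambda}.
\]
At the other embeddings of $H$ the normalised value of $P$ is at most $|P|$, and at finite places it is at most $1$. Each entry of $\mathbf z$ has height $nh$. The product formula yields
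\[
2^r\bigl(\lambda-\log(Ct)\bigr)\le[H:\IQ]\bigl(\log|P|+2tnh\bigr)\le Cdh\,tS.
\]
Hence $\lambda\le Cdh\,S^{3/2}2^{-r/2}+\log(Ct)\le Cdh\,S^{-3/2}$. This contradicts $\lambda=dh/S$.
\end{proof}

\subsection{Approximation by hypersurfaces}

\begin{prop}\label{prop:pair}
Let $D_1,D_2\subset X$ be fixed irreducible hypersurfaces over $\IQbar$. Let $x_1,x_2\in\cP$ be conjugates of $x$ that cling to $D_1$ and $D_2$, respectively. Then $D_1$ is not special, $D_1$ and $D_2$ are Hecke equivalent, and a subsequence of $(x_1,x_2)$ lies on a fixed Hecke correspondence.
\end{prop}
\begin{proof}
The first claim follows from Lemma \ref{lem:cm}(iv). The point $(x_1,x_2)$ clings to $D_1\times D_2$, so it is not free by Proposition \ref{prop:codim2}. Pass to a subsequence on which it lies in a set $W$ as in Proposition \ref{prop:free}. Write $x_1=\pi(\tau)$ and $x_2=\pi(\gamma\tau)$, where $\gamma$ defines a component of $W$. Let $\widetilde D_2$ be a component of $\pi^{-1}(D_2)$ closest to $\gamma\tau$. Then $x_1$ clings to the irreducible hypersurface $D_3=\pi(\gamma^{-1}\widetilde D_2)$. If $D_3=D_1$ infinitely often, we conclude by Lemma \ref{lem:geom}(ii).

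Suppose instead that $D_3\ne D_1$. Let $k$ be a field of definition of $D_1$ and $D_2$. Let $D_4\supseteq D_3$ be the union of the components other than $D_1$ of the first projection of $W\cap(X\times D_2)$. It is defined over $k$ and has small degree. Each point of $W$ is a pair of abelian varieties linked by an isogeny of small degree. Since points of bounded height are dense in $D_2$, points of small height are dense in $D_4$. So $D_4$ is small.

Hence some homogeneous polynomial $G$ over $k$ of small size vanishes on $D_4$ but not on $D_1$. The set $Y=D_1\cap\{G=0\}$ is small and has codimension at least two. At $x_1$, the polynomial $G$ and the equations of $D_1$ take values at most $e^{-dh/S}$ with $S$ small. By Theorem \ref{thm:brown}, $x_1$ clings to $Y$. This contradicts Propositions \ref{prop:free} and \ref{prop:codim2} with $n=1$.
\end{proof}

\begin{cor}\label{cor:real}
If a conjugate $x'$ of $x$ clings to a fixed irreducible hypersurface $D$ over $\IQbar$, then $D$ is not special and is of real type.
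\end{cor}
\begin{proof}
Apply Proposition \ref{prop:pair} to $x',\overline{x'}$ and $D,\overline D$. Then $D$ is not special. Along a subsequence, $x'$ lies in $R=\{u;\ (u,\overline u)\in T\}$ for a fixed Hecke correspondence $T$. The set $R\cap D$ is semi-algebraic over the real algebraic numbers, so its Zariski closure $Y$ is defined over $\IQbar$. Together with the cusps, $R$ is compact. {\L}ojasiewicz's inequality on this set gives
\[
\dist(x',Y\cup\{\text{cusps}\})\le C\dist(x',D)^{1/C}.
\]
So $x'$ clings to $Y$. Propositions \ref{prop:free} and \ref{prop:codim2} force $Y=D$.
\end{proof}

\section{Archimedean estimates}\label{sec:arch}

In this section $f$ is a fixed form over a number field $k\subset\IC$, and $D$ is its zero set in $X$.

\subsection{Conjugates that are close to the divisor}

We use a variant of Linnik's count of close pairs.

\begin{lem}\label{lem:bulk}
For each $\epsilon\in(0,1/(4g))$ there is $\eta>0$ such that at most $d\Delta^{-\eta}$ conjugates $x'$ satisfy $\rho(x',D)\le\Delta^{-\epsilon}$.
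\end{lem}
\begin{proof}
Put $\delta=\Delta^{-\epsilon}$. We first count pairs of distinct points of $\cP$ at distance at most $4\delta$. Choose lifts $\tau,\tau'\in K$ at this distance, with lattices $\Lambda,\Lambda'$. The element
\[
\theta=-\frac{(\tau-\tau')(\overline\tau-\overline{\tau'})}{(\tau-\overline\tau)(\tau'-\overline{\tau'})}\in F^\times
\]
has all its conjugates in $(0,C\delta^2]$. The ideals
\[
\fB=(\tau-\tau')\fc(\Lambda\Lambda')^{-1},\qquad\fB'=(\tau-\overline{\tau'})\fc(\Lambda\overline{\Lambda'})^{-1}
\]
are integral. Let $\mathfrak D$ and $\mathfrak d$ be the different and the discriminant of $K/F$. From $\Lambda\overline\Lambda\mathfrak D=(\tau-\overline\tau)\fc\cO_K$ and the same identity for $\Lambda'$ we get
\[
\N_{K/F}(\fB)=\theta\mathfrak d,\qquad\N_{K/F}(\fB')=(1+\theta)\mathfrak d.
\]
So $\theta\in\mathfrak d^{-1}$, which leaves at most $C\delta^{2g}\Delta$ values. For each of them there are $\Delta^{o(1)}$ pairs $(\fB,\fB')$. Such a pair determines $[\Lambda\Lambda']$, and it determines $[\Lambda]^2$ up to classes from $F$. By Lemma \ref{lem:cm}(i) there are at most $\delta^{2g}\Delta^{1+o(1)}$ close pairs. Since $\delta^{2g}\ge\Delta^{-1/2}$, this remains true if we include the diagonal.

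Let $\eta>0$. By Lemma \ref{lem:cm}(iii), the number of conjugates of depth greater than $\Delta^\eta$ is $o(d\Delta^{-\eta})$. On the $1$-neighbourhood of the part of $\cS$ with depth at most $\Delta^\eta$, the map $\pi_\nu$ is at most $\Delta^{C\eta}$-to-one. The hypersurface $D$ has finite volume. By Lelong's inequality, its preimage has volume at least $\delta^{2g-2}/C$ in each ball of radius $\delta/2$ centred on it. So the remaining conjugates within $\delta$ of $D$ lie in at most $\Delta^{C\eta}\delta^{2-2g}$ balls of radius $2\delta$. By the Cauchy--Schwarz inequality, applied to each set $\cP$, their number is at most
\[
\bigl(\Delta^{C\eta}\delta^{2-2g}\cdot\delta^{2g}\Delta^{1+o(1)}\bigr)^{1/2}\le d\Delta^{C\eta-\epsilon}.
\]
It remains to take $\eta$ sufficiently close to $0$.
\end{proof}

\subsection{Conjugates that are very close to the divisor}

Fix one of the maps $\pi_\nu$. Put $m=2g$ and identify $\tau\in\IH^g$ with $a=(\Ree\tau,\Imm\tau)\in\IR^m$. We write $f(a)$ for the Fourier series of the modular form $f$ at the corresponding cusp. On $\cS'$, $|f(a)|$ and $\|f(\pi_\nu(\tau))\|$ agree up to bounded factors.

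The next lemma says that $f$ cannot be very small along an algebraic arc through a generic CM point.

\begin{lem}\label{lem:arc}
For each $B\ge1$ there is $B'$ with the following property. Let $a\in\cS$ represent a conjugate $x'$ of depth $y$. Let $G_1,\dots,G_{m-1}$ be integer polynomials of size at most $\lD^B$ whose differentials are independent at $a$. Then their real level curve through $a$ contains an arc of length at most $\exp(-\lD^B)$ from $a$ to a point $a'$ with $|f(a')|\ge\exp(-y\lD^{B'})$.
\end{lem}
\begin{proof}
Write $\partial_i=\partial/\partial\tau_i$. Cover the complement of the elliptic points by finitely many affine open sets $U$ over $\IQbar$ with two properties. Some projective coordinate $\vartheta$ has no zero on $U$, and there is $u\in\IQbar[U]$ such that no $u_i=\partial_iu$ has a zero above $U$. Put $w_i=\partial_iu_i/u_i$. For $\psi\in\IQbar[U]$ and $i\ne j$, the expressions
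\[
\frac{\partial_i\psi}{u_i},\qquad\frac{\partial_ju_i}{u_iu_j},\qquad\frac{\partial_iw_i-w_i^2/2}{u_i^2}
\]
are unaffected by a change of variables in $\mathrm{PGL}_2(\IC)^g$. So they are modular functions. They are regular on $U$ and are quotients of series with algebraic Fourier coefficients, so they lie in $\IQbar[U]$.

These relations turn the $\partial_i$ into algebraic vector fields on $\mathcal J=U\times\mathbb G_m^g\times\mathbb A^g$, where the last coordinates are the $u_i$ and $w_i$. For each $\gamma\in\mathrm{PGL}_2(\IC)^g$, the map $\pi_\nu\circ\gamma$ together with its functions $u_i,w_i$ is a solution $j_\gamma$ with values in $\mathcal J$. A M\"obius transformation can have any invertible $2$-jet. So every point of $\IC^g\times\mathcal J$ lies on the graph of some $j_\gamma$.

By Lemmas \ref{lem:dist} and \ref{lem:cm}(iv) and {\L}ojasiewicz's inequality, we can choose $U$ with $\dist(x',X^*\smallsetminus U)\ge e^{-Cy\lD}$. Then $1/\vartheta$ and the affine coordinates of $j_1$ are bounded by $e^{Cy\lD}$ on a polydisc of radius $e^{-Cy\lD}$ about $\tau$. Here we use Cauchy's estimates. To bound the $1/u_i$, we use that $\vartheta^2/(u_1\cdots u_g)^\kappa$ is regular on $U$, where $\kappa$ is the weight of $\vartheta$.

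Below, $B_1,B_2,\dots$ are sufficiently large constants depending on $B$. Let $\mathcal V$ be the vector field on $\IC^m$ that sends a function $G$ to the Jacobian determinant of $(G_1,\dots,G_{m-1},G)$. Its non-constant trajectories lie on algebraic curves. With $\tau_i=a_i+\sqrt{-1}\,a_{g+i}$, extend it to $\IC^m\times\mathcal J$ by adding $\sum_i\mathcal V(\tau_i)\partial_i$. Since $\mathcal V(a)$ is real and non-zero, Liouville's inequality gives $\max_i|\mathcal V(\tau_i)(a)|\ge\exp(-\lD^{B_1})$.

Put $\psi=f/\vartheta^{\deg f}$ and $\omega=(a,j_1(\tau))$. Gabrielov's theorem \cite{Gabrielov} bounds the order of vanishing of a polynomial along a non-constant trajectory, if finite, by a polynomial in the degrees involved. So $\psi$ vanishes on the trajectory through any non-singular point at which $\mathcal V^l\psi=0$ for all $l\le\lD^{B_2}$.

Suppose these equations have a solution $\omega'\in\IC^m\times\mathcal J$ within $\exp(-y\lD^{B_3})$ of $\omega$. Then $\tau$ is not constant on the trajectory through $\omega'$. This trajectory lies over the graph of some $j_\gamma$, and so it gives a germ of an algebraic curve in $\pi_\nu^{-1}(D)$. By Lemma \ref{lem:geom}(i), the image of $\omega'$ in $U$ lies in $D^{\rm sp}$. This contradicts Lemma \ref{lem:cm}(iv). Theorem \ref{thm:brown} therefore provides $l\le\lD^{B_2}$ with
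\[
|\mathcal V^l\psi(\omega)|\ge\exp(-y\lD^{B_4}).
\]

Follow the trajectory through $\omega$ for complex times of modulus at most $2\delta$, where $\delta=\exp(-y\lD^{B_5})$. It stays above our polydisc, so $|\psi|\le e^{Cy\lD}$ on it. By Cauchy's estimate, $|\psi|\ge\exp(-y\lD^{B_6})$ at some time of modulus at most $\delta$. By the two-constants theorem for the disc of radius $2\delta$ slit along $[-\delta,\delta]$, we have $|\psi|\ge\exp(-y\lD^{B_7})$ at some real time in $[-\delta,\delta]$. This gives the required point $a'$.
\end{proof}

We use the notions of format and degree of a restricted sub-Pfaffian set from \cite{BNZ}. A set defined by a first-order formula of bounded length from polynomials of degree $\lD^{O(1)}$ in a fixed Pfaffian chain has bounded format and degree $\lD^{O(1)}$. These bounds do not depend on the box to which the chain is restricted.

\begin{lem}\label{lem:cover}
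Let $1\le n\le m$. Let $E\subset[-\Delta,\Delta]^n$ be a restricted sub-Pfaffian set of dimension less than $n$, bounded format, and degree $\lD^{O(1)}$. Consider the algebraic points of degree at most $C$ and height at most $C\lD$ within distance $\exp(-\lD^{n+4})$ of $E$. They are covered by the zero sets of $\lD^{O(1)}$ non-zero integer polynomials of size at most $C\lD^{n+2}$.
\end{lem}
\begin{proof}
Rescale the box to $[0,1]^n$, which changes heights by at most $C\lD$. Put $t=\lceil\lD^{n+1}\rceil$ and $N=\lfloor(t^{n+1}/(5\,n!))^{1/n}\rfloor$. Then $N\le\lD^{n+3}$ and $N/(t\lD)\to\infty$. The parametrisation lemma in \cite[\S1.2]{BNZ} gives $\lD^{O(1)}$ maps $\varphi:(0,1)^{n-1}\to E$ whose derivatives up to order $N$ are bounded by $1$, and whose images together are $e^{-2N}$-dense in $E$.

Fix $\varphi$. For a monomial of degree at most $t$ in its coordinates, the derivatives of order $l\le N$ are bounded by $t^l$. So its Taylor coefficients of order less than $N$ at the centre of the cube are at most $e^{nt}$, and the remainder is at most $(nt)^N/N!\le e^{-3N}$. There are at least $t^n/n!$ monomials and at most $N^{n-1}$ such coefficients. Since $t^{n+1}/n!\ge5N^n$, the box principle gives a non-zero integer polynomial $G$ of degree at most $t$, with coefficients at most $e^t$, for which these Taylor coefficients of $G\circ\varphi$ are at most $e^{-2N}$.

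Hence $|G|\le e^{-N}$ within distance $2e^{-2N}$ of the image of $\varphi$. At our algebraic points, a non-zero value of $G$ is at least $e^{-Ct\lD}$ by Liouville's inequality. So $G$ vanishes at those that lie in this neighbourhood. Undoing the rescaling proves the lemma.
\end{proof}

\begin{prop}\label{prop:count}
There is a constant $A$ such that at most $\lD^A$ conjugates $x'$ satisfy $\|f(x')\|\le\exp(-y(x')\lD^A)$.
\end{prop}
\begin{proof}
Let $B\ge m+4$ be large in terms of $g$, let $B'$ come from Lemma \ref{lem:arc}, and put $R=\lD^{B'+1}$. Let $\mathcal A\subset\cS$ be the set of representatives of conjugates with $|f(a)|\le e^{-Ry}$. It suffices to show $\#\mathcal A\le\lD^{O(1)}$.

Let $f_R$ consist of the terms of the Fourier series whose index has trace at most $CR$. Then $|f-f_R|\le e^{-Ry}$ on $\cS'$. The set
\[
\Sigma=\{a\in\cS'\cap[-\Delta,\Delta]^m;\ |f_R(a)|\le2e^{-Ry}\}
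\]
contains $\mathcal A$, and $|f|\le3e^{-Ry}$ on it. The function $|f_R|^2$ is a polynomial of degree at most $CR$ in finitely many fixed exponentials of $\Imm\tau$ and trigonometric functions of the bounded variable $\Ree\tau$. So $\Sigma$ has bounded format and degree $\lD^{O(1)}$.

We prove the following claim by descending induction on $n=m,\dots,0$. The set $\mathcal A$ is covered by $\lD^{O(1)}$ sets which, after renumbering the coordinates, have the form
\[
W=\{a\in\IR^m;\ G_i(a)=0\text{ and }(\partial G_i/\partial a_i)(a)\ne0\text{ for }n<i\le m\},
\]
with $G_i\in\IZ[a_1,\dots,a_i]$ of size at most $\lD^{m+3}$. For $n=m$ there is nothing to prove.

Let $n\ge1$ and $a\in\mathcal A\cap W$. Note that $W$ is a manifold of dimension $n$. Apply Lemma \ref{lem:arc} to the polynomials $a_1,\dots,a_{n-1},G_{n+1},\dots,G_m$. Liouville's inequality bounds $|\partial G_i/\partial a_i|$ from below at $a$, so by the choice of $B$ the resulting arc stays in $W$. By the choice of $R$ its endpoint is not in $\Sigma$. So $a$ lies within $\exp(-\lD^B)$ of the boundary of $\Sigma\cap W$ in $W$.

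This boundary has dimension less than $n$. Apply Lemma \ref{lem:cover} to its projection to the first $n$ coordinates. We find that each $a\in\mathcal A\cap W$ is a zero of one of $\lD^{O(1)}$ non-zero polynomials in $\IZ[a_1,\dots,a_n]$. Some partial derivative $G_n$ of this polynomial, possibly of order $0$, vanishes at $a$ and has non-zero gradient there. There are $\lD^{O(1)}$ possibilities for $G_n$. Renumbering $a_1,\dots,a_n$ completes the induction step.

For $n=0$, each $W$ has at most $\prod_i\deg G_i$ points by B\'ezout's Theorem.
\end{proof}

\section{Proof of the theorems}\label{sec:proofs}

We first prove Theorem \ref{thm:quant}. Let $f$ be any form over $k$. By Proposition \ref{prop:free}, no conjugate of $f$ vanishes at a conjugate of $x$. The product formula gives
\[
m_f(x):=(\deg f)h-n_f(x)=-\frac1{[k(x):\IQ]}\sum_{\sigma:k(x)\to\IC}\log\|f^\sigma(\sigma x)\|,
\]
and we have $-C\le m_f(x)\le(\deg f)h$.

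\begin{lem}\label{lem:reduce}
Suppose $m_f(x)\ge\epsilon_0h$ for a fixed $\epsilon_0>0$. Then there are an embedding $\iota:k\to\IC$ and a component of the zero set of $f^\iota$ in $X$ to which, along a subsequence, a conjugate of $x$ clings.
\end{lem}
\begin{proof}
After passing to a subsequence, there is a fixed $\iota$ such that $\lambda(x')=\log^+\|f^\iota(x')\|^{-1}$ satisfies
\[
\sum_{x'}\lambda(x')\ge\epsilon_1dh,\qquad\epsilon_1=\epsilon_0/[k:\IQ].
\]
Let $D$ be the zero set of $f^\iota$ in $X$. {\L}ojasiewicz's inequality and Lemma \ref{lem:dist} give
\begin{equation}\label{eq:loj}
\lambda(x')\le C\bigl(y(x')+\log^+\rho(x',D)^{-1}\bigr).
\end{equation}
We divide the conjugates into three classes.

The first consists of those with $\rho(x',D)>\Delta^{-\epsilon}$. By \eqref{eq:loj} and Lemma \ref{lem:cm}(iii), they contribute at most $Cd(1+\epsilon\lD)$, with $C$ independent of $\epsilon$. Since $h\ge\lD/C$, we can fix $\epsilon<1/(4g)$ so that this is at most $\epsilon_1dh/4$.

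The second consists of the remaining conjugates with $\lambda(x')\le y(x')\lD^A$, where $A$ is as in Proposition \ref{prop:count}. By Lemma \ref{lem:bulk} there are at most $d\Delta^{-\eta}$ of them. Those of depth at most $\Delta^{\eta/2}$ contribute at most $d\Delta^{-\eta/2}\lD^A$. By Lemma \ref{lem:cm}(iii) and $g\ge2$, the others contribute at most $d\Delta^{-\eta/2+o(1)}$.

The third class has at most $\lD^A$ elements by Proposition \ref{prop:count}, and it must contribute at least $\epsilon_1dh/2$. So some conjugate satisfies $\lambda(x')\ge\epsilon_1dh/(2\lD^A)$. By \eqref{eq:loj} and Lemma \ref{lem:cm}(ii), it clings to $D$. Along a subsequence it clings to one component.
\end{proof}

Suppose part (i) of Theorem \ref{thm:quant} fails for infinitely many $x$. Since $h\to\infty$, we then have $m_f(x)\ge\epsilon h$. Lemma \ref{lem:reduce} and Corollary \ref{cor:real} produce a non-special component of real type, contrary to the hypothesis.

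Suppose part (ii) fails for infinitely many $x$. Then
\[
\sum_i\frac{m_{f_i}(x)}{\deg f_i}>(2^{g-1}s+\epsilon)h,
\]
and each term is at most $h$. So, along a subsequence, there are more than $2^{g-1}s$ fixed indices $i$ with $m_{f_i}(x)\ge\epsilon h/q$. For each of them, Lemma \ref{lem:reduce} gives an embedding $\iota_i$ and a conjugate $x_i$ that clings to a component $D_i$ of the zero set of $f_i^{\iota_i}$. Applying complex conjugation where necessary, we may assume that the $\iota_i$ belong to a fixed set of $s$ embeddings. The $x_i$ lie in $2^{g-1}$ sets $\cP$. Hence, along a further subsequence, two indices $i\ne j$ share both the embedding and the set $\cP$. By Proposition \ref{prop:pair}, $D_i$ and $D_j$ are Hecke equivalent, contrary to the hypothesis. This proves Theorem \ref{thm:quant}.\qed

\begin{proof}[Proof of Theorem \ref{thm:finite}]
By Theorem \ref{thm:quant}(i) with $\epsilon=1/2$ and Lemma \ref{lem:cm}(i), all but finitely many generic CM points satisfy $n_f(x)\ge h(x)/2\ge(\log|\Delta_K|)/C>0$. These points are not integral.
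\end{proof}

\end{document}
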